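\documentclass[11pt,reqno]{article}
\usepackage[a4paper,width=15cm,height=24cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[authoryear,round]{natbib}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\IE}{\mathbb{E}}
\newcommand{\IP}{\mathbb{P}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\II}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\bigo}{\mathrm{O}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\Log}{\operatorname{Log}}

\begin{document}

\title{\bf\large DERANDOMISING FAST MIXING GLAUBER DYNAMICS,
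WITH APPLICATIONS TO COUNTING GRAPH COLOURINGS}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a deterministic polynomial time approximation scheme for the number of
proper $q$-colourings of any graph of maximum degree $\Delta$, provided that
$q\geq(1+e^{-1/2}+\delta)\Delta+1/4$, where $1+e^{-1/2}<1.607$. The exponent
in the running time depends only on $\delta>0$. Earlier deterministic
algorithms need $1.809\Delta$ colours when $\Delta$ is bounded, and
$(2+\delta)\Delta$ colours when it is not. The algorithm follows one greedily
chosen path of a Glauber dynamics, with error controlled by Stein's method,
and then extrapolates through a new zero-free region. Strong spatial mixing
follows in the same range.
\end{abstract}

\section{Introduction}

A guiding belief in approximate counting is that whatever can be estimated by
running a fast mixing Markov chain can also be estimated without randomness.
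Methods that support it include correlation decay (\citet{Weitz}),
interpolation in zero-free regions (\citet{Barvinok}, \citet{PR}), and linear
programs built from couplings (\citet{CFGZZ}). The standard test case is the
number of proper $q$-colourings of a graph of maximum degree $\Delta$.
Since \citet{Vigoda}, it has been known that this number can be approximated
in randomised polynomial time whenever $q>11\Delta/6$. For deterministic
algorithms the same statement has been available only when $\Delta$ is
bounded.

We remove this restriction, and also lower the constant to $1.607$
(Theorem~\ref{thm:count} below). Our starting point is the idea of \citet{RR},
found independently by \citet{BN}. If $X$ is stationary for a Glauber dynamics
with generator $\cA$, and $f$ solves the Stein equation $\cA f=h-\IE h(X)$,
then $\IE h(Y)-\IE h(X)=\IE\cA f(Y)$ for any $Y$, and the size of $f$ can be
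read from the contraction of the dynamics. They use this to assess a given
approximation $Y$. We use it to \emph{construct} an approximation with
polynomially many atoms.

Let $P$ be a transition matrix on a finite set $\Omega$ in which each state has
at most two successors, and put $\cA:=P-I$. Let $\Phi$ map $\Omega$ to a
Euclidean space, possibly of very large dimension, and define the kernel
$K(x,y):=\langle\Phi(x),\Phi(y)\rangle$.

\begin{theorem}\label{thm:stein}
Assume that $K(x,x)\leq R$ for all $x$, and let $m\geq1$ and $y_0\in\Omega$.
There is a deterministic rule, using $\bigo(m^2)$ values of $K$, each known to
within $R/(8m)$, that produces a path $y_0,\ldots,y_m$ with the following
property. Let $Y$ have the empirical distribution of $y_0,\ldots,y_{m-1}$.
Then for any random $X\in\Omega$, any $h:\Omega\to\IR$, and any function of the
form $f=\langle\psi,\Phi(\cdot)\rangle$,
\begin{equation}\label{eq:stein}
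|\IE h(X)-\IE h(Y)|\leq\|\cA f-h+\IE h(X)\|_\infty+5\|\psi\|\sqrt{R/m}.
\end{equation}
\end{theorem}

\begin{remark}
The rule never sees $f$ or $\psi$. To apply the theorem we need only show that
an approximate solution of the Stein equation \emph{exists} with small
$\|\psi\|$, for some kernel that can be evaluated. The norm $\|\psi\|$ takes
the place of the Lipschitz constant of $f$ in \citet{RR}. Their bound also
involves the conditional probabilities of $Y$, which are typically degenerate
when $Y$ has few atoms.
\end{remark}

\begin{remark}
The rule is a form of the kernel herding of \citet{CWS}, applied to the
martingale increments of the chain. Related deterministic samplers are the
rotor walks of \citet{HP}, the herded Gibbs sampler of \citet{Bornn}, and the
Stein points of \citet{SteinPoints}. The theorem itself is easy, and the work
is in finding the kernel.
\end{remark}

\subsection{Hard-core model on a fixed graph}

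Let $H$ be a graph on $N$ vertices, which we call sites. The hard-core model
with fugacity $\lambda>0$ gives each independent set $S$ probability
$\lambda^{|S|}/\Xi_H(\lambda)$, where $\Xi_H(\lambda)$ is the normalising
constant. An \emph{$\eps$-approximation} of a positive number is a rational
that differs from it by a factor of at most $e^{\eps}$. Throughout,
$0<\eps<1/2$.

\begin{proposition}\label{prop:hc}
Assume that every closed neighbourhood in $H$ has at most $d$ sites, and that
$\lambda$ is rational with $\lambda d\leq1/4$. Then an $\eps$-approximation of
$\Xi_H(\lambda)$ can be computed deterministically in time polynomial in $N$,
$1/\eps$ and the bit length of $\lambda$. The polynomial does not depend
on~$d$.
\end{proposition}

For comparison, the algorithm of \citet{Weitz} has an exponent of order
$\log d$. An exponent free of $d$ was very recently obtained by \citet{YZ},
throughout the uniqueness regime, by compressing an expansion of the
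vertex-deletion recursion. We therefore claim only the proof of
Proposition~\ref{prop:hc}, through Theorem~\ref{thm:stein}, and not its
conclusion. It is the computational step in our main application.

\subsection{Proper colourings}

Fix $0<\delta<1$, and let $q$ and $\Delta$ be positive integers with
\begin{equation}\label{eq:cond}
q\geq\bigl(1+e^{-1/2}+\delta\bigr)\Delta+\tfrac14.
\end{equation}
Write $s:=q-\Delta$. We work with lists of colours, so that boundary conditions
are included.

\begin{definition}
An \emph{instance} $I$ is a finite simple graph of maximum degree at most
$\Delta$, together with a list of colours $L_v$ for each vertex $v$, such that
\[
\deg(v)+s\leq|L_v|\leq q.
\]
A \emph{partial colouring} gives each vertex $v$ either a colour from $L_v$ or
the blank symbol $*$, so that adjacent vertices never have the same colour.
(Adjacent blanks are allowed.) Let $Z_I(z)$ be the sum over partial colourings
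of $z^{\#\text{blanks}}$.
\end{definition}

Thus $Z_I(0)$ is the number of proper list colourings. Taking
$L_v=\{1,\ldots,q\}$ for every $v$ gives the number of proper $q$-colourings.

\begin{theorem}\label{thm:count}
For each $\delta$ there are a constant $C$ and a deterministic algorithm with
the following property. Given $q$ and $\Delta$ satisfying~\eqref{eq:cond}, an
instance $I$ with $n$ vertices, and $\eps$, it returns an $\eps$-approximation
of $Z_I(0)$ in time $(nq/\eps)^{C}$.
\end{theorem}

When $t$ is large, $Z_I(t)$ is a hard-core partition function covered by
Proposition~\ref{prop:hc}. The next result allows us to pass from there to
$t=0$. It is important that the width of the region is proportional to $q$.

\begin{theorem}\label{thm:zero}
There is an absolute constant $c_0>0$ such that, under~\eqref{eq:cond},
$Z_I(z)\neq0$ for every instance $I$ and every complex $z$ within distance
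$c_0\delta^2q$ of $[0,\infty)$.
\end{theorem}

Its proof also gives strong spatial mixing.

\begin{corollary}\label{cor:ssm}
Assume~\eqref{eq:cond}. Let $I$ and $I'$ be instances on the same graph whose
lists agree at all vertices at distance less than $\ell$ from $w$, where
$\ell\geq1$. If $X$ and $X'$ are uniform proper list colourings of $I$
and~$I'$, then for every colour $c$,
\[
|\IP(X_w=c)-\IP(X'_w=c)|\leq Ce^{-\ell/C},
\]
where $C$ depends only on $\delta$.
\end{corollary}

We now compare these results with earlier work on arbitrary graphs.
Randomised algorithms were given by \citet{Jerrum} for $q>2\Delta$, by
\citet{Vigoda} for $q>11\Delta/6$, by \citet{CDMPP} for
$q\geq(11/6-\eps_0)\Delta$ with $\eps_0\approx10^{-5}$, and by \citet{CV} for
$q\geq1.809\Delta$ and $\Delta\geq125$.

For deterministic algorithms and bounded $\Delta$, the required ratio
$q/\Delta$ was reduced to $2.581$ by \citet{LY}, building on \citet{GK}, then
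to $2$ by \citet{LSS}, and to about $1.998$ by \citet{BBR}. \citet{CFGZZ}
reached the two ranges of \citet{CDMPP} and \citet{CV} through coupling
independence; see also \citet{SS}, who derive zero-freeness from that property.
In all of these algorithms the exponent grows with~$\Delta$.

Closest to Theorem~\ref{thm:count} is \citet{YZ}, where the exponent depends
only on $\delta$ and the condition is $q\geq(2+\delta)\Delta$. Their algorithm
has the same two stages as ours, a high temperature computation followed by
analytic extrapolation. Theorem~\ref{thm:count} replaces their constant $2$,
and the constant $1.809$ for bounded degree, by $1.607$. With $\delta=0.07$,
condition~\eqref{eq:cond} holds whenever $q\geq1.809\Delta$ and $\Delta\geq2$,
so a single polynomial time algorithm covers all the randomised ranges above.
There is also a gain for small degrees, as the smallest admissible values of
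$q$ show:
\[
\begin{array}{l|ccccc}
\Delta & 4&5&6&10&125\\ \hline
\text{\citet{CFGZZ}} & 8&10&11&19&227\\
\text{Theorem~\ref{thm:count}} & 7&9&10&17&202
\end{array}
\]
Corollary~\ref{cor:ssm} may be compared with the constant $1.763\ldots$ of
\citet{GMP} and \citet{GKM}, which requires the graph to be triangle-free. Far
fewer colours suffice on trees and on graphs of large girth; see \citet{CLMM}.

After a short discussion, we prove Theorem~\ref{thm:stein} and
Proposition~\ref{prop:hc} in Section~\ref{sec:general}, and the results on
colourings in Section~\ref{sec:col}.

\subsection{Discussion}

The two parts of the argument have separate roles. Stein's method keeps
$\Delta$ out of the exponent, and the range of $q$ is decided by
Theorem~\ref{thm:zero}.

The usual threshold $2\Delta$ arises because a vertex has $\Delta$ neighbours,
each of which takes a given colour with probability at most $1/(q-\Delta)$.
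This bound on the probability can be nearly attained. Our observation is that
when it is, the probability hardly responds to perturbations. Indeed, the
probability is a ratio $\rho/A$, where $\rho\leq1$ is the chance that the
colour is available and $A\geq q-\Delta$ is the mean number of available
colours. We bound the response of $\log\rho$ in terms of $\log(1/\rho)$, and
the response of $A$ in terms of $A-(q-\Delta)$. The second bound,
Lemma~\ref{lem:mean}, comes from counting repeated colours among the
neighbours, and holds however many triangles there are.

An approximation scheme is expected to exist for all $q\geq\Delta+1$, and we do
not reach that range. Also, the exponent $C$ that our proof gives grows quickly
as $\delta\to0$.

\section{General approximation result}\label{sec:general}

In this section we prove Theorem~\ref{thm:stein}, and then construct a kernel
for the hard-core model. The use of a generator in the method of \citet{Stein}
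goes back to \citet{Barbour}.

\begin{proof}[Proof of Theorem~\ref{thm:stein}]
Put
\[
M(x,y):=\Phi(y)-\sum_{y'}P(x,y')\Phi(y'),\qquad
D_j:=\sum_{i<j}M(y_i,y_{i+1}).
\]
Suppose that $y_0,\ldots,y_j$ have been chosen, where $j<m$. For a successor
$y$ of $y_j$, the number $\langle D_j,M(y_j,y)\rangle$ is a linear combination
of $\bigo(m)$ values of $K$, with coefficients of total absolute value at most
$4m$. It can therefore be computed to within $R/2$. Let $y_{j+1}$ be a
successor with the smallest computed value.

Since $\sum_yP(y_j,y)M(y_j,y)=0$, the true value is nonpositive for some
successor, and so it is at most $R$ for $y_{j+1}$. Also $\|M(x,y)\|^2\leq4R$.
Hence $\|D_{j+1}\|^2\leq\|D_j\|^2+6R$, and $\|D_m\|\leq\sqrt{6Rm}$. Now
\[
m\,\IE\cA f(Y)=\sum_{j<m}\bigl(Pf(y_j)-f(y_j)\bigr)
=f(y_m)-f(y_0)-\langle\psi,D_m\rangle,
\]
which has absolute value at most
$\|\psi\|\sqrt R\,(2+\sqrt{6m})\leq5\|\psi\|\sqrt{Rm}$. The triangle inequality
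gives~\eqref{eq:stein}.
\end{proof}

For the rest of the section, assume the hypotheses of
Proposition~\ref{prop:hc}. Label the sites by $\IZ_N$, let $B(i)$ be the closed
neighbourhood of $i$, and let $X\in\{0,1\}^N$ have the hard-core distribution.
We use the following Glauber dynamics with systematic scan, on
$\Omega=\IZ_N\times\{0,1\}^N$. From the state $(i,x)$, replace $x_i$ by a
Bernoulli variable with mean
\[
\lambda\prod_{k\in B(i)}(1-x_k),
\]
and replace $i$ by $i+1$. An occupied site is vacated with probability one, and
an unblocked site is occupied with probability $\lambda$, so each update is
reversible for the law of $X$. Fix a site $o$, and put $h(i,x):=x_o$.

It is convenient to index spins by the time at which they are written. Given
the initial state $(i,x)$, let $\sigma(j):=i+j-1\in\IZ_N$. Put
$\xi_j:=x_{\sigma(j)}$ for $-N<j\leq0$, and for $j\geq1$ let $\xi_j$ be the
value written by the $j$th update. Write $k\prec j$ if $j-N\leq k<j$ and
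$\sigma(k)\in B(\sigma(j))$. For each $j\geq1$ there are at most $d$ such $k$,
and
\begin{equation}\label{eq:update}
\IP(\xi_j=1\mid\xi_k,\ k<j)=\lambda\prod_{k\prec j}(1-\xi_k).
\end{equation}

As in \citet{RR}, we solve the Stein equation by summing over time, and control
the sum by coupling.

\begin{lemma}\label{lem:solve}
Let $\ell\geq1$, $T:=\ell N$ and $f:=-\sum_{j=0}^{T-1}P^jh$. Then
$\|\cA f-h+\IE X_o\|_\infty\leq4^{-\ell}$.
\end{lemma}

\begin{proof}
We have $\cA f=h-P^Th$. Run the dynamics from $(i,x)$ and from $(i,X)$ with the
same uniform variables, and let $e_j$ be the probability that the $j$th updates
write different values. Always $e_j\leq\lambda\leq1/4$, and for $j>N$,
\eqref{eq:update} gives
\[
e_j\leq\lambda\sum_{k\prec j}e_k\leq\tfrac14\max_{j-N\leq k<j}e_k.
\]
Hence $e_j\leq4^{-\lceil j/N\rceil}$. The site $o$ is updated during the last
$N$ of the $T$ steps, so $|P^Th(i,x)-\IE X_o|\leq4^{-\ell}$.
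\end{proof}

The next lemma expands the terms of $f$. The sets that appear are analogues of
the clans of ancestors of \citet{FFG}. For $j,\tau\geq1$ define
\[
w_j(i,x):=\prod_{k\prec j,\ k\leq0}(1-\xi_k)\in\{0,1\},\qquad
g_\tau(i,x):=\IP(\xi_\tau=1).
\]
Let $\cU_\tau$ be the family of sets $U\subseteq\{1,\ldots,\tau\}$ that contain
$\tau$, and in which every $k\in U\setminus\{\tau\}$ satisfies $k\prec j$ for
some $j\in U$. This family depends on $i$ but not on $x$.

\begin{lemma}\label{lem:expand}
We have
$g_\tau=\sum_{U\in\cU_\tau}(-1)^{|U|-1}\lambda^{|U|}\prod_{j\in U}w_j$.
\end{lemma}

\begin{proof}
For $l\geq0$ and $U\subseteq\{l+1,\ldots,\tau\}$, let
\[
G_l(U):=\prod_{j\in U}\ \prod_{k\prec j,\ k\leq l}(1-\xi_k).
\]
Then $g_\tau=\lambda\IE G_{\tau-1}(\{\tau\})$ and $G_0(U)=\prod_{j\in U}w_j$.
Let $l\geq1$. If no $j\in U$ has $l\prec j$, then $G_l(U)=G_{l-1}(U)$.
Otherwise $G_l(U)=G_{l-1}(U)(1-\xi_l)$, and by~\eqref{eq:update},
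\[
\IE G_l(U)=\IE G_{l-1}(U)-\lambda\IE G_{l-1}(U\cup\{l\}).
\]
Apply this for $l=\tau-1,\ldots,1$.
\end{proof}

We have no efficient way to sum over $\cU_\tau$. For a kernel, however, it is
enough to sum weights that \emph{dominate} $\lambda^{|U|}$, and these are
supplied by a recursion over trees.

\begin{lemma}\label{lem:kernel}
There are $\Phi$ and $\psi$ such that the function $f$ of Lemma~\ref{lem:solve}
equals $\langle\psi,\Phi(\cdot)\rangle$, and
\[
\|\Phi(i,x)\|^2\leq T+1\quad\text{for all }(i,x),\qquad
\|\psi\|^2\leq N^3(T+1).
\]
The kernel can be evaluated to within $\eta$ in time polynomial in $T$,
$\log(1/\eta)$ and the bit length of $\lambda$.
\end{lemma}

\begin{proof}
Fix $i$. For $u\in\{0,1\}^T$ and $1\leq j\leq T$, define recursively
\begin{equation}\label{eq:Q}
Q_j(u):=\lambda u_j\prod_{k\prec j,\ k\geq1}\bigl(1+Q_k(u)\bigr).
\end{equation}
Since $(1+2\lambda)^d\leq e^{1/2}<2$, induction gives
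$0\leq Q_j\leq2\lambda<1$. Expanding the products and using $u_j^2=u_j$, we can
write
\[
Q_\tau(u)=\sum_{U\subseteq\{1,\ldots,\tau\}}a_\tau(U)\prod_{j\in U}u_j,
\qquad a_\tau(U)\geq0,\qquad\sum_Ua_\tau(U)\leq1.
\]
Given $U\in\cU_\tau$, choose for each $k\in U\setminus\{\tau\}$ a parent
$j\in U$ with $k\prec j$. In expanding $Q_j$, select $Q_k$ from the factor
$1+Q_k$ exactly when $j$ is the parent of $k$. Starting from $Q_\tau$, this
produces the term $\lambda^{|U|}\prod_{j\in U}u_j$. Therefore
\begin{equation}\label{eq:dom}
a_\tau(U)\geq\lambda^{|U|},\qquad U\in\cU_\tau.
\end{equation}

Let $\Phi_\tau(i,x)$ have coordinates
$\sqrt{a_\tau(U)}\prod_{j\in U}w_j(i,x)$, indexed by $U$. Then
\[
\langle\Phi_\tau(i,x),\Phi_\tau(i,x')\rangle
=Q_\tau\bigl((w_j(i,x)w_j(i,x'))_j\bigr)\leq1.
\]
By Lemma~\ref{lem:expand} and~\eqref{eq:dom},
$g_\tau(i,\cdot)=\langle\psi_{i,\tau},\Phi_\tau(i,\cdot)\rangle$, where
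\[
\|\psi_{i,\tau}\|^2=\sum_{U\in\cU_\tau}\frac{\lambda^{2|U|}}{a_\tau(U)}
\leq\sum_Ua_\tau(U)\leq1.
\]
Let $\Phi(i,x):=(x_o,\Phi_1(i,x),\ldots,\Phi_T(i,x))$, with different values of
$i$ placed in orthogonal subspaces. For $j<T$, the function $P^jh(i,\cdot)$ is
$x_o$ if $o$ is not updated in the first $j$ steps. Otherwise it is
$g_\tau(i,\cdot)$, where $\tau\leq j$ is the time of the last update of $o$.
Each of these $T+1$ cases occurs for at most $N$ values of $j$. Summing over
the $N$ values of $i$ gives the bound on $\|\psi\|$.

To evaluate the kernel, run~\eqref{eq:Q} and round each $Q_j$ down to a
multiple of $\eta/(2T)$. On $[0,2\lambda]^d$, the right side of~\eqref{eq:Q} is
Lipschitz in the supremum norm with constant
$\lambda d(1+2\lambda)^d\leq1/2$. So each $Q_j$ has error at most $\eta/T$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:hc}]
By Theorem~\ref{thm:stein} and Lemmas~\ref{lem:solve} and~\ref{lem:kernel},
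\[
|\IE X_o-\IE h(Y)|\leq4^{-\ell}+5N^{3/2}(\ell N+1)m^{-1/2}.
\]
Thus $\IE X_o$ can be computed to within $\eta$ in time polynomial in $N$,
$1/\eta$ and the bit length of $\lambda$. The same holds for every induced
subgraph of $H$. If $p_j$ is the occupation probability of the $j$th site in
the subgraph induced by the first $j$ sites, then
$\Xi_H(\lambda)=\prod_j(1-p_j)^{-1}$. Since $p_j\leq\lambda\leq1/4$, it
suffices to take $\eta=\eps/(4N)$.
\end{proof}

\section{Proof of colouring results}\label{sec:col}

To prove Theorem~\ref{thm:zero}, we compare ratios of partition functions at a
complex point with their values at a nearby real point, by induction on the
number of vertices. This scheme, and the telescoping products in it, come from
\citet{GK} and \citet{LSS}. \citet{BBR} went below $2\Delta$ within the scheme
by using local information to improve the bounds on marginals. The new step
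here is Lemma~\ref{lem:mean}, and the way it is combined with
Lemma~\ref{lem:void}.

Note that~\eqref{eq:cond} implies
\begin{equation}\label{eq:s}
s\geq1,\qquad\Delta\leq2s,\qquad q\leq3s,\qquad
\frac{e^{-1/2}\Delta}{s-1/4}\leq\frac1{1+\delta}.
\end{equation}
Put $\gamma:=1+1/(2s)$ and $L_w^*:=L_w\cup\{*\}$. Let $I-w$ be the instance $I$
with the vertex $w$ deleted. For $c\in L_w^*$, let $I^{w,c}$ be obtained from
$I-w$ by removing $c$ from the lists of the neighbours of $w$; removing $*$
does nothing. Both are again instances.

Call a vertex $v$ \emph{loose} if $|L_v|\geq\deg(v)+s+1$. The neighbours of $w$
are loose in $I-w$. A loose vertex of $I$ other than $w$ remains loose in
$I^{w,c}$. Removing one colour from the list of a loose vertex leaves an
instance.

Given $I$ and $w$, define the rational functions of $z$
\[
\rho_c:=\frac{Z_{I^{w,c}}}{Z_{I-w}}\quad(c\in L_w^*),\qquad
A:=\frac{Z_I}{Z_{I-w}}=z+\sum_{c\in L_w}\rho_c,
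\]
and put $p_c:=\rho_c/A$ for $c\in L_w$ and $p_*:=z/A$. At a real point
$t\geq0$, every $Z_I(t)$ is positive, by greedy colouring, and the weights
$t^{\#\text{blanks}}$ define a random partial colouring. Then $(p_c)$ is the
marginal law at $w$ in $I$. For $c\in L_w$, $\rho_c$ is the probability in
$I-w$ that no neighbour of $w$ has colour $c$. Hence, at $t$,
\begin{equation}\label{eq:real}
A\geq s;\qquad\text{and if $w$ is loose,}\quad A\geq s+1,\quad
\frac{p_c}{1-p_c}=\frac{\rho_c}{A-\rho_c}\leq\frac1s\quad(c\in L_w).
\end{equation}

Until the end of the proof of Theorem~\ref{thm:zero}, fix a small $\kappa>0$, a
real $t\geq0$, and a complex $z$ with $|z-t|\leq\kappa^2s$. A rational function
written with a hat is evaluated at $z$, and without a hat at $t$. All constants
in $\bigo(\cdot)$ are absolute, and $\kappa$ is smaller than a suitable
absolute constant. We write $\Log$ for the principal logarithm.

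Say that the pair $(I,w)$ is \emph{good} if $Z_{I-w}(z)\neq0$ and there are
complex numbers $(\phi_c)_{c\in L_w^*}$ with
\begin{equation}\label{eq:good}
\phi_*=0,\qquad\hat\rho_c=\rho_ce^{\phi_c},\qquad
|\phi_a-\phi_b|\leq\kappa\quad\text{for all }a,b\in L_w^*.
\end{equation}
In that case put $\bar\phi:=\sum_{c\in L_w^*}p_c\phi_c$, so that $|\phi_c|$,
$|\bar\phi|$ and $|\phi_c-\bar\phi|$ are at most $\kappa$. Let $\mathrm S(n)$
be the statement that $(I,w)$ is good for every instance $I$ with at most $n$
vertices and every vertex $w$ of $I$.

\begin{lemma}\label{lem:marg}
If $(I,w)$ is good, then $Z_I(z)\neq0$, and for $c\in L_w$,
\begin{equation}\label{eq:marg}
\hat A=A\bigl(1+\bar\phi+\bigo(\kappa^2)\bigr),\qquad
\hat p_c=p_c\bigl(1+\phi_c-\bar\phi+\bigo(\kappa^2)\bigr).
\end{equation}
If in addition $w$ is loose, then
\begin{equation}\label{eq:logmarg}
\Log\frac{1-\hat p_c}{1-p_c}
=-\frac{p_c}{1-p_c}\bigl(\phi_c-\bar\phi+\bigo(\kappa^2)\bigr).
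\end{equation}
\end{lemma}

\begin{proof}
We have $\hat A/A=(z-t)/A+\sum_{c\in L_w^*}p_ce^{\phi_c}$, and
$|z-t|/A\leq\kappa^2$. This gives~\eqref{eq:marg}, and in particular
$\hat A\neq0$. Then~\eqref{eq:logmarg} follows because $p_c/(1-p_c)\leq1$,
by~\eqref{eq:real}.
\end{proof}

The empty instance has $Z=1$. So under $\mathrm S(n)$, no instance with at most
$n$ vertices has a zero at $z$. The next lemma says that the probability of
avoiding a colour responds little if it is close to one.

\begin{lemma}\label{lem:void}
Assume $\mathrm S(n)$. Let $J$ be an instance with at most $n$ vertices, let
$U$ be a set of at most $\Delta$ loose vertices of $J$, and let $J'$ be
obtained by removing a colour $c$ from the lists of the vertices in $U$. Put
$r:=Z_{J'}/Z_J$. Then $\hat r=re^{\zeta}$, where
\[
|\zeta|\leq\gamma\kappa\log(1/r)+\bigo(\kappa^2)=\bigo(\kappa).
\]
\end{lemma}

\begin{proof}
Remove $c$ from the lists one at a time, skipping those that do not contain it.
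Then $r=\prod_j(1-\pi_j)$, where $\pi_j$ is the marginal of $c$ at the $j$th
vertex, in the instance reached just before its list is changed. That vertex is
still loose, so $y_j:=\pi_j/(1-\pi_j)\leq1/s$ and $\sum_jy_j\leq2$.
By~\eqref{eq:logmarg}, we can take $\zeta$ with
$|\zeta|\leq\kappa\sum_jy_j+\bigo(\kappa^2)$. Finally,
$\log(1/r)=\sum_j\log(1+y_j)\leq2$, and
\[
y_j\leq(1+y_j/2)\log(1+y_j)\leq\gamma\log(1+y_j).\qedhere
\]
\end{proof}

Suppose that $\mathrm S(n)$ holds and that $I$ has at most $n$ vertices. Apply
the lemma to $J=I-w$ and the neighbours of $w$. The resulting $\zeta$ equals
$\phi_c$, since both are $\bigo(\kappa)$ and they have the same exponential.
Hence
\begin{equation}\label{eq:rho}
|\phi_c|\leq\gamma\kappa\log(1/\rho_c)+\bigo(\kappa^2),\qquad c\in L_w.
\end{equation}

We now show that $A$ responds little if it is close to its lower bound.

\begin{lemma}\label{lem:mean}
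Assume $\mathrm S(n)$. If $I$ has at most $n$ vertices and $w$ is loose, then
\[
|\bar\phi|\leq(1+\gamma)\kappa\Bigl(1-\frac{s+1}{A}\Bigr)+\bigo(\kappa^2).
\]
\end{lemma}

\begin{proof}
Let $v_1,\ldots,v_k$ be the neighbours of $w$, and put $J:=I-w$. For
$c\in L_{v_j}^*$, let $p_{j,c}$ and $e_{j,c}$ be the quantities $p_c$ and
$\phi_c-\bar\phi$ of the pair $(J,v_j)$. Thus, for each $j$,
\begin{equation}\label{eq:centred}
\sum_cp_{j,c}=1,\qquad\sum_cp_{j,c}e_{j,c}=0,\qquad|e_{j,c}|\leq\kappa.
\end{equation}
For $c\in L_{v_j}\cap L_w$, let $r_{j,c}$ and $\zeta_{j,c}$ be given by
Lemma~\ref{lem:void} for the instance $J^{v_j,c}$, its loose vertices
$v_1,\ldots,v_{j-1}$, and the colour $c$. For all other $c\in L_{v_j}^*$, put
$r_{j,c}=\zeta_{j,c}=0$.

Then $\sum_cp_{j,c}r_{j,c}$ is the probability in $J$ that $v_j$ has a colour
of $L_w$ which does not appear on $v_1,\ldots,v_{j-1}$. Counting each
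unavailable colour at its first appearance,
\begin{equation}\label{eq:first}
A=t+|L_w|-\sum_{j,c}p_{j,c}r_{j,c}.
\end{equation}
Since $w$ is loose, it follows that
\begin{equation}\label{eq:excess}
E:=\sum_{j,c}p_{j,c}(1-r_{j,c})=A-t-(|L_w|-k)\leq A-(s+1).
\end{equation}

Equation~\eqref{eq:first} holds for all $t\geq0$, so it is an identity of
rational functions, and it holds at $z$ too. Subtracting, and using
Lemmas~\ref{lem:marg} and~\ref{lem:void}, $k\leq2s$ and $|z-t|\leq\kappa^2s$,
we get
\[
\hat A-A=-\sum_{j,c}p_{j,c}r_{j,c}(e_{j,c}+\zeta_{j,c})+\bigo(\kappa^2s).
\]
By~\eqref{eq:centred},
\[
\Bigl|\sum_{j,c}p_{j,c}r_{j,c}e_{j,c}\Bigr|
=\Bigl|\sum_{j,c}p_{j,c}(1-r_{j,c})e_{j,c}\Bigr|\leq\kappa E.
\]
By Lemma~\ref{lem:void} and the inequality $r\log(1/r)\leq1-r$,
\[
\Bigl|\sum_{j,c}p_{j,c}r_{j,c}\zeta_{j,c}\Bigr|
\leq\gamma\kappa E+\bigo(\kappa^2s).
\]
So $|\hat A-A|\leq(1+\gamma)\kappa E+\bigo(\kappa^2s)$. Divide by $A\geq s$,
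and use~\eqref{eq:marg} and~\eqref{eq:excess}.
\end{proof}

The constant $e^{-1/2}$ comes from the following inequality.

\begin{lemma}\label{lem:calc}
If $u,v\geq0$, $u+v\leq1$ and $x\in\IR$, then
\[
ue^{-|u+x|/\gamma}+ve^{-|v-x|/\gamma}\leq\exp\Bigl(\frac{|x|-1}{2\gamma}\Bigr).
\]
\end{lemma}

\begin{proof}
The function $y\mapsto y^{1/\gamma}$ is concave and vanishes at zero. So the
left side is at most $(ue^{-|u+x|}+ve^{-|v-x|})^{1/\gamma}$, and it is enough
to prove the inequality with $1$ in place of $\gamma$. By symmetry, assume
$x\geq0$. Since $ue^{-u}$ increases on $[0,1]$, assume also that $u=1-v$. We
must show that
\[
F(x):=e^{(1-x)/2}\bigl(ue^{-u-x}+ve^{-|v-x|}\bigr)\leq1.
\]
On $[0,v]$, $F$ is a nonnegative combination of exponentials, hence convex. On
$[v,\infty)$ it is decreasing. It remains to check $x=0$ and $x=v$. By
concavity of $ye^{-y}$ on $[0,1]$, we have
$F(0)=e^{1/2}(ue^{-u}+ve^{-v})\leq1$. Also
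\[
F(v)=e^{u/2}(1-u+u/e)\leq\exp\bigl(u(1/e-1/2)\bigr)\leq1.\qedhere
\]
\end{proof}

These estimates bound the contribution of one neighbour to the recursion.

\begin{lemma}\label{lem:one}
Assume $\mathrm S(n)$, let $I$ have at most $n$ vertices, and let $w$ be loose.
Define
\[
T_c:=\frac{p_c}{1-p_c}(\phi_c-\bar\phi)\quad\text{for }c\in L_w,
\]
and $T_c:=0$ for all other colours and for $c=*$. Then for all $a$ and $b$,
\[
|T_a-T_b|\leq\bigl(1+\bigo(\kappa)\bigr)\frac{\kappa e^{-1/2}}{s-1/4}.
\]
\end{lemma}

\begin{proof}
Choose $\omega$ with $|\omega|=1$ and $\omega(T_a-T_b)=|T_a-T_b|$. Put
$x:=\Re(\omega\bar\phi)/\kappa$. Put
$e_c:=\Re(\omega(\phi_c-\bar\phi))/\kappa$ for $c\in L_w$, and $e_c:=0$
otherwise. Let $u:=\max(e_a,0)$ and $v:=\max(-e_b,0)$. If both are positive
then $u+v=e_a-e_b\leq1$ by~\eqref{eq:good}, and otherwise $u+v\leq1$ because
$|e_c|\leq1$. By~\eqref{eq:real},
\[
|T_a-T_b|\leq\frac{\kappa(\rho_au+\rho_bv)}{A-1},
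\]
where a term is omitted if its factor $u$ or $v$ is zero.

If $u>0$ then $\Re(\omega\phi_a)=\kappa(u+x)$, and if $v>0$ then
$\Re(\omega\phi_b)=\kappa(x-v)$. In these respective cases,
\eqref{eq:rho} gives
\[
\rho_a\leq\bigl(1+\bigo(\kappa)\bigr)e^{-|u+x|/\gamma},\qquad
\rho_b\leq\bigl(1+\bigo(\kappa)\bigr)e^{-|v-x|/\gamma}.
\]
By Lemma~\ref{lem:mean},
\[
\frac{|x|}{2\gamma}\leq\frac{|x|}{1+\gamma}\leq1-\frac{s+1}A+\bigo(\kappa)
\leq\log\frac A{s+1}+\bigo(\kappa).
\]
Lemma~\ref{lem:calc} and the bound $A\geq s+1$ now give
\[
|T_a-T_b|\leq\bigl(1+\bigo(\kappa)\bigr)
\frac{\kappa e^{-1/(2\gamma)}A}{(A-1)(s+1)}
\leq\bigl(1+\bigo(\kappa)\bigr)\frac{\kappa e^{-1/(2\gamma)}}{s}.
\]
Finally,
$e^{-1/(2\gamma)}=e^{-1/2}e^{1/(4s+2)}\leq e^{-1/2}s/(s-1/4)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:zero}]
We prove $\mathrm S(n)$ by induction, the case $n=0$ being empty. Assume
$\mathrm S(n-1)$, let $I$ have $n$ vertices, and let $w$ have neighbours
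$v_1,\ldots,v_k$. Then $Z_{I-w}(z)\neq0$, and Lemma~\ref{lem:void} applied to
$I-w$ provides $\phi_c=\bigo(\kappa)$ with $\hat\rho_c=\rho_ce^{\phi_c}$ for
$c\in L_w$. Put $\phi_*:=0$. We must bound $|\phi_a-\phi_b|$ for distinct
$a,b\in L_w^*$.

Let $J_j$ be obtained from $I-w$ by removing $a$ from the lists of
$v_1,\ldots,v_{j-1}$, and $b$ from the lists of $v_{j+1},\ldots,v_k$. This is
an instance with $n-1$ vertices in which $v_j$ is loose. Let $\pi_{j,c}$ be the
marginal of $c$ at $v_j$ in $J_j$ if $c\in L_{v_j}$, and let it be zero
otherwise (in particular for $c=*$). Removing $c$ from the list of $v_j$
multiplies $Z_{J_j}$ by $1-\pi_{j,c}$. Removing $a$ at $v_j$ in $J_j$ gives the
same instance as removing $b$ at $v_{j+1}$ in $J_{j+1}$. The following product
therefore telescopes:
\[
\frac{\rho_a}{\rho_b}=\frac{Z_{I^{w,a}}}{Z_{I^{w,b}}}
=\prod_{j=1}^k\frac{1-\pi_{j,a}}{1-\pi_{j,b}}.
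\]
Compare its values at $z$ and $t$, using~\eqref{eq:logmarg},
\eqref{eq:real} and $k\leq2s$. Writing $T_{j,c}$ for the quantity $T_c$ of the
pair $(J_j,v_j)$, we find
\[
\phi_a-\phi_b=-\sum_{j=1}^k(T_{j,a}-T_{j,b})+\bigo(\kappa^2).
\]
No multiple of $2\pi i$ appears, since both sides are $\bigo(\kappa)$. By
Lemma~\ref{lem:one} and~\eqref{eq:s},
\[
|\phi_a-\phi_b|\leq\kappa\Bigl(\frac1{1+\delta}+\bigo(\kappa)\Bigr).
\]
This is at most $\kappa$ if $\kappa=c_1\delta$, for a small enough absolute
constant $c_1>0$. So $(I,w)$ is good, and the induction is complete.

By Lemma~\ref{lem:marg}, $Z_I(z)\neq0$ for every instance. As $t\geq0$ was
arbitrary and $q\leq3s$, the theorem holds with $c_0=c_1^2/3$.
\end{proof}

It remains to extrapolate. The next lemma combines the polynomial change of
variable of \citet[Section~2.2]{Barvinok} with Lagrange interpolation. For
$0<\theta<1$, let $D_\theta$ be the set of complex numbers at distance less
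than $\theta$ from $[0,9]$.

\begin{lemma}\label{lem:extra}
For each $\theta$ there is $C\geq2$ with the following property. For every
$k\geq1$ one can compute, in time polynomial in $k$, rationals
$t_0,\ldots,t_k\in[8,9]$ and $b_0,\ldots,b_k$, with $\sum_jb_j=1$ and
$\sum_j|b_j|\leq C^k$, such that every $F$ analytic on $D_\theta$ satisfies
\[
\Bigl|F(0)-\sum_{j=0}^kb_jF(t_j)\Bigr|\leq Ce^{-k/C}\sup_{D_\theta}|F|.
\]
\end{lemma}

\begin{proof}
For rational $r\in(0,1)$, put $\Lambda:=-\log(1-r)$. On the closed unit disc,
the function $-\Lambda^{-1}\Log(1-ru)$ has real part in $[-(\log2)/\Lambda,1]$
and imaginary part at most $\pi/(2\Lambda)$ in absolute value. Take $r$ close
to one, truncate the Taylor series far enough out, and divide by the value at
$u=1$. This gives a polynomial $\chi$ with nonnegative rational coefficients,
$\chi(0)=0$ and $\chi(1)=1$, such that $9-9\chi$ maps the closed unit disc into
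$D_\theta$. By continuity it does so also on the closed disc of some radius
$\beta>1$. Fix a rational $0<u_*<\min(1,\beta-1)$ with $\chi(u_*)\leq1/9$.
These choices depend only on $\theta$.

Put $u_j:=ju_*/k$, and
\[
t_j:=9-9\chi(u_j),\qquad b_j:=\prod_{l\neq j}\frac{1-u_l}{u_j-u_l}.
\]
These are Lagrange weights, so they sum to one, and
\[
\sum_j|b_j|\leq\Bigl(\frac k{u_*}\Bigr)^k\sum_{j=0}^k\frac1{j!\,(k-j)!}
\leq\Bigl(\frac{2e}{u_*}\Bigr)^k.
\]
Hermite's remainder formula, applied to $G(u):=F(9-9\chi(u))$, gives
\[
G(1)-\sum_jb_jG(u_j)=\frac1{2\pi i}\oint_{|u|=\beta}
\frac{G(u)}{u-1}\prod_{j=0}^k\frac{1-u_j}{u-u_j}\,du.
\]
The right side has modulus at most
$\beta(\beta-1)^{-1}(\beta-u_*)^{-k-1}\sup_{D_\theta}|F|$, and $\beta-u_*>1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:count}]
Let $H$ have sites $(v,c)$ with $c\in L_v$. Join two sites if they have the
same vertex, or if they have the same colour and adjacent vertices. The
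independent sets of $H$ are the partial colourings, so
\[
Z_I(t)=t^n\,\Xi_H(1/t),\qquad t>0.
\]
There are at most $nq$ sites, and closed neighbourhoods have size at most
$q+\Delta\leq2q$. Hence Proposition~\ref{prop:hc} applies whenever $t\geq8q$.

Put $\theta:=c_0\delta^2/2$. By Theorem~\ref{thm:zero}, the function
$F(z):=\log\bigl(Z_I(qz)/Z_I(9q)\bigr)$ has an analytic branch on the convex
set $D_\theta$ which is real on $[0,9]$. The $n$ zeros of $z\mapsto Z_I(qz)$
are at distance at least $\theta$ from $D_\theta$. So $|F'|\leq n/\theta$ and
$|F|\leq10n/\theta$ on $D_\theta$. By Lemma~\ref{lem:extra} and $\sum_jb_j=1$,
\[
\Bigl|\log Z_I(0)-\sum_{j=0}^kb_j\log Z_I(qt_j)\Bigr|
\leq\frac{10Cn}{\theta}e^{-k/C},
\]
where $C$ depends only on $\delta$. The right side is at most $\eps/3$ for
$k=\lceil C\log(30Cn/(\theta\eps))\rceil$.

Use Proposition~\ref{prop:hc} to compute each $\log Z_I(qt_j)$ to within
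$\eps/(3C^k)$. Since $C^k$ is bounded by a power of $n/\eps$ that depends only
on $\delta$, this takes the required time. The weighted sum is then within
$2\eps/3$ of $\log Z_I(0)$, and we return an $(\eps/3)$-approximation of its
exponential.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ssm}]
We may assume that $c\in L_w$. Let $H$ and $H'$ be the graphs built from $I$
and $I'$ in the previous proof, and let $\lambda\leq1/(8q)$. We claim the
following. If the lists agree at all vertices at distance less than $l$ from
$v$, then for any set $S$ of sites, the occupation probabilities of a site
$o=(v,a)$ in $H-S$ and in $H'-S$ differ by at most $4^{-l}$. Here an absent
site has probability zero.

The claim is trivial for $l=0$. For $l\geq1$, the site $o$ is in both graphs or
in neither, and we may assume it is in both. List its at most $2q$ neighbours
in $H\cup H'$ as $o_1,o_2,\ldots$. In either graph, the odds that $o$ is
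occupied are $\lambda\prod_j(1-\pi_j)$, where $\pi_j$ is the occupation
probability of $o_j$ after deleting $S$ and $o,o_1,\ldots,o_{j-1}$. By
induction, the two odds differ by at most $2q\lambda4^{-(l-1)}\leq4^{-l}$, and
hence so do the probabilities.

Let $F(z)$ be the difference between the functions $p_c$ of $(I,w)$ and of
$(I',w)$, evaluated at $qz$. By the claim, $|F|\leq4^{-\ell}$ on $[8,9]$. By
the proof of Theorem~\ref{thm:zero} and~\eqref{eq:marg}, $F$ is analytic and
bounded by $4$ on $D_\theta$, with $\theta=c_0\delta^2/2$.
Lemma~\ref{lem:extra} gives
\[
|F(0)|\leq4Ce^{-k/C}+C^k4^{-\ell},
\]
and the result follows on taking $k=\lceil\ell\log2/\log C\rceil$ and enlarging
the constant.
\end{proof}

\end{document}
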